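\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,enumerate}

\newcommand\ba{{\mathbb A}}
\newcommand\bc{{\mathbb C}}
\newcommand\bd{{\mathbb D}}
\newcommand\bff{{\mathbb F}}
\newcommand\bp{{\mathbb P}}
\newcommand\bq{{\mathbb Q}}
\newcommand\br{{\mathbb R}}
\newcommand\bz{{\mathbb Z}}
\newcommand\qbar{\overline{\mathbb Q}}
\newcommand\cc{{\mathcal C}}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\out}{Out}
\DeclareMathOperator{\teich}{Teich}
\DeclareMathOperator{\mcg}{Mod}
\DeclareMathOperator{\dlog}{dlog}

\newtheorem{thm0}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lema}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cnt}[thm]{Construction}
\numberwithin{equation}{section}

\title[Braid monodromy and rigidity]
{Braid monodromy and Mostow rigidity of varieties over number fields}
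\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth variety of dimension at least two defined over a number field has a basis of Zariski open sets which are rigid in the sense of Mostow and Siu: their homotopy type determines them, as complex varieties, up to complex conjugation. As a consequence, every such variety contains an open set whose conjugates at the different archimedean places have pairwise non-isomorphic fundamental groups.
\end{abstract}

\maketitle

Let $X$ be an algebraic variety over a number field $K$. Each embedding $\sigma:K\to\bc$ produces a complex variety $X_\sigma$. These conjugate varieties are isomorphic as schemes, so invariants such as the \'etale fundamental group cannot tell them apart. The varieties $X_\sigma$ and $X_{\bar\sigma}$ are always homeomorphic. Serre \cite{se} discovered that other conjugates may have different topological fundamental groups.

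Our aim is to show that, locally for the Zariski topology, Serre's phenomenon is the rule. In dimension at least two, after removing a suitable divisor, the topology of $X_\sigma$ determines the complex variety itself.

\smallbreak
For plane curves, the topology of conjugate varieties was studied by Artal, Carmona and Cogolludo \cite{acc}. They add to a curve its non-transversal vertical lines and prove that the embedded topology of the resulting \emph{fibered curve} determines the braid monodromy. Using finite quotients of braid groups, they then separate two curves conjugate over $\bq(\sqrt2)$. Conjugate line arrangements with different groups were found in \cite{acgm}. For projective surfaces, Bauer, Catanese and Grunewald \cite{bcg} and Gonz\'alez-Diez and Jaikin-Zapirain \cite{gj} used quotients of products of curves to show that every automorphism of $\qbar$, other than the identity and complex conjugation, changes some fundamental group. All these results concern specially built varieties. So do the classical theorems in which topology determines the complex structure, such as Siu's strong rigidity of locally symmetric varieties \cite{siu}.

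\smallbreak
Throughout, a \emph{variety} is smooth, connected and quasi-projective, over $\bc$ unless otherwise stated, and $\pi_1$ is the topological fundamental group. We write $V^c$ for $V$ with the conjugate complex structure. An \emph{antimorphism} $V\to U$ is a morphism $V^c\to U$. A group homomorphism is \emph{admissible} if its kernel is finitely generated and its image has finite index.

\begin{thm0}\label{main}
Let $X$ be a variety of dimension $n\ge2$ over $\qbar\subset\bc$. Every point of $X(\qbar)$ has a basis of Zariski neighborhoods $U$ which are affine and aspherical and have the following properties.
\begin{enumerate}[\rm(a)]
\item For any complex variety $V$, every admissible homomorphism $\pi_1(V)\to\pi_1(U)$ is induced by a unique morphism or antimorphism $V\to U$.
\item If $\dim V=n$, every homotopy equivalence $V\to U$ is homotopic to a unique isomorphism or anti-isomorphism.
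\end{enumerate}
The same holds for every connected finite \'etale cover of $U$.
\end{thm0}

In particular $\out\pi_1(U)$ is the group of automorphisms and anti-automorphisms of $U$. Two such open sets have commensurable groups only if, up to complex conjugation, they have a common finite \'etale cover. For conjugate varieties we obtain the strongest possible separation.

\begin{thm0}\label{conj}
Let $X$ be a geometrically connected variety of dimension at least two over a number field $K$. There is a dense affine open set $U\subset X$, defined over $K$, such that for any embeddings $\sigma,\tau:K\to\bc$,
\[
\pi_1(U_\sigma)\cong\pi_1(U_\tau)\quad\Longleftrightarrow\quad\tau\in\{\sigma,\bar\sigma\}.
\]
In particular, every curve in $\bp^2_K$ is contained in a curve over $K$ whose complement has this property.
\end{thm0}

The arithmetic hypothesis is necessary, and this gives a criterion in the spirit of Belyi's theorem.

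\begin{thm0}\label{crit}
A complex variety of dimension at least two is birational to a variety defined over $\qbar$ if and only if it has a dense Zariski open subset $U$ such that every variety homeomorphic to $U$ is isomorphic to $U$ or to $U^c$.
\end{thm0}

All three statements fail for curves. Earlier higher-dimensional versions of Belyi's theorem use branch curves without equisingular deformations (Paranjape \cite{pa}) or Lefschetz pencils (Gonz\'alez-Diez \cite{gd}), and do not separate a variety from its conjugates. Theorem \ref{main} is also a topological counterpart of the anabelian neighborhoods of Schmidt and Stix \cite{ss}, who use the \'etale fundamental group together with its Galois action. Here only an abstract discrete group is given.

\smallbreak
In the plane the open sets are easy to describe. Let $\cc\subset\bc^2$ be a curve over $\qbar$, in general coordinates. Choose a Belyi map $\beta$ of large degree sending $\infty$ and the non-transversal values of $\cc\cup\{y(y-1)=0\}$ to $\{0,1,\infty\}$. Then $U$ is the complement of
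\[
\cc\cup\{y=0\}\cup\{y=1\}\cup\{y=\beta(x)\}
\]
and of all the non-generic vertical lines of this curve. We first recover the braid monodromy from the group, as a holomorphic object on $V$. The graph of $\beta$ and the Schwarz lemma then fix the position of the vertical lines.

In \S1 we collect notation and known results. In \S2 we transport functions from $U$ to $V$. This uses Arapura's theorem, as in the work of Catanese \cite{ca}, and a functional equation of the kind familiar in birational anabelian geometry \cite{bt,to}. In \S3 we identify the braid monodromy of the transported functions, and in \S4 we treat the base curve. Theorem \ref{main} is proved in \S5, and Theorems \ref{conj} and \ref{crit} in \S6.

\section{Settings and definitions}

A map \emph{induces} a homomorphism of fundamental groups if it does so up to an inner automorphism of the target. Admissibility is preserved by composition and by restriction to subgroups of finite index. We set
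\[
T:=\bp^1\setminus\{0,1,\infty\},\qquad \bff:=\pi_1(T).
\]
The smooth completion of a curve $C$ is $\bar C$. Cohomology is rational unless otherwise stated, and $F^\bullet$ is the Hodge filtration. We will use the following classical fact repeatedly.

\begin{fact}\label{normal}
In a finitely generated free group, or in a lattice of $PSL(2,\br)$, a finitely generated normal subgroup of infinite index is trivial.
\end{fact}

For a unit $u$ on a variety $V$, let $[u]\in H^1(V,\bz)$ be the class of $\dlog u/2\pi i$. By \cite{de}, the logarithmic $p$-forms on a normal crossing compactification map isomorphically onto $F^pH^p(V,\bc)$. Exponentiating integrals, we see that an integral class is the class of a unit if and only if it lies in $F^1$. The unit is then unique up to a constant factor. Taking residues, we see that a unit on a dense open subset of $V$ whose class extends to $V$ is a unit on $V$.

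\begin{lema}\label{tripod}
Let $u,v:V\to T$ be non-constant morphisms or antimorphisms with $u^*=v^*$ on $H^1(T)$. Then $u=v$.
\end{lema}

\begin{proof}
Complex conjugation on $T$ acts as $-1$ on $H^1(T)$. So it is enough to consider morphisms with $u^*=\varepsilon v^*$, $\varepsilon=\pm1$, and to show that $\varepsilon=1$ and $u=v$. We have $u=cv^\varepsilon$ and $1-u=c'(1-v)^\varepsilon$ for non-zero constants $c,c'$. As $v$ is not constant, this forces $\varepsilon=c=c'=1$.
\end{proof}

A \emph{pencil} on $V$ is a surjective morphism $V\to C$, with connected general fiber, onto a smooth curve with $\chi(C)<0$. A non-constant morphism from $V$ to a curve of negative Euler characteristic factors through a unique pencil, which we call \emph{its} pencil. The multiple fibers make $C$ an orbifold, whose fundamental group $G_C$ is a lattice in $PSL(2,\br)$. The map $\pi_1(V)\to G_C$ is onto. Its kernel is the image of the group of a general fiber, so it is finitely generated \cite[\S5]{ca}.

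Let $H(C)\subset H^1(V)$ be the image of $H^1(C)$. It is a mixed Hodge substructure. If $[u]\in H(C)$, then $\dlog u$ is pulled back from $C$, so $u$ is a unit on $C$.

If $C_1,C_2$ are distinct pencils, a general fiber of the first dominates $C_2$. Hence $V\to C_1\times C_2$ is dominant and $H(C_1)\cap H(C_2)=0$.

\begin{lema}\label{cup}
Let $V\to C_1\times C_2$ be a dominant morphism to a product of smooth curves. The kernel of $H^1(C_1)\otimes H^1(C_2)\to H^2(V)$ consists of classes of type $(1,1)$ in $H^1(\bar C_1)\otimes H^1(\bar C_2)$.
\end{lema}

\begin{proof}
The kernel is a mixed Hodge structure of weights $\ge2$. Its $F^2$ vanishes, since a non-zero logarithmic $2$-form has non-zero pull-back. Thus $(1,1)$ is its only possible Hodge type.
\end{proof}

The next lemma is the orbifold form of \cite[Theorem 5.4]{ca}.

\begin{lema}\label{transfer}
Let $\varphi:\pi_1(V)\to\pi_1(U)$ be admissible and surjective, and let $U\to C$ be a pencil. There is a pencil $V\to C'$ such that $\varphi$ descends to an isomorphism $G_{C'}\to G_C$.
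\end{lema}

\begin{proof}
Arapura's theorem \cite[V.1.7]{ar} concerns the set of characters $\xi$ of $\pi_1(V)$ with $H^1(V,\xi)\ne0$. It says that each positive-dimensional component through $1$ consists of the characters pulled back from one pencil. As $\chi(C)<0$, the characters of $\pi_1(C)$ lie in such a component. Let $C'$ be its pencil.

The kernel of $\pi_1(V)\to G_{C'}$ maps to a finitely generated normal subgroup of $G_C$ which dies in $H_1(C)$. This subgroup is trivial by Fact \ref{normal}. The resulting surjection $G_{C'}\to G_C$ has finitely generated kernel, so it is injective by the same fact.
\end{proof}

We call $C'$ the \emph{counterpart} of $C$. Since $H(C')=\varphi^*H(C)$, distinct pencils have distinct counterparts.

We finish with some known results on surfaces.

\begin{fact}\label{surf}
Consider oriented surfaces of finite type and negative Euler characteristic.
\begin{enumerate}[\rm(i)]
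\item A $\pi_1$-injective map of compact surfaces which sends boundary to boundary is homotopic, as a map of pairs, to a covering \cite[Theorem 13.1]{he}.
\item A map $S'\to S$ of closed surfaces, of degree $d>0$, with $\chi(S')=d\chi(S)$ is homotopic to a covering \cite{ed}.
\item A primitive closed geodesic on a hyperbolic surface has a simple closed lift in some finite cover \cite{sc}.
\end{enumerate}
\end{fact}

\begin{fact}\label{is}
Let $\Phi$ be a non-constant holomorphic map from the universal cover of a variety $V$ to the Teichm\"uller space of a surface $S$ of finite type, equivariant for $\mu:\pi_1(V)\to\mcg(S)$.
\begin{enumerate}[\rm(i)]
\item $\Phi$ is the only non-constant $\mu$-equivariant holomorphic map \cite{is}. Hence a mapping class which commutes with the image of $\mu$ fixes every value of $\Phi$.
\item The image of $\mu$ is infinite and irreducible \cite{sh,ds}, so it contains a pseudo-Anosov class \cite{iv}.
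\end{enumerate}
\end{fact}

Both parts reduce to the case $\dim V=1$ by restriction to curves.

\section{Fibered varieties and their units}

Let $M_m$ be the space of ordered $m$-tuples of distinct points of $T$, and let $P_m:=\pi_1(M_m)$. Thus $M_m$ is the moduli space of spheres with $m+3$ labeled punctures, and $P_m$ acts freely on the corresponding Teichm\"uller space.

\begin{dfn}
Let $B$ be a variety and let $a=(a_1,\dots,a_m):B\to M_m$, $m\ge1$, be a morphism with every $a_j$ non-constant. The associated \emph{fibered variety} is
\[
U:=\{(b,x)\in B\times T\mid x\ne a_j(b),\ j=1,\dots,m\}.
\]
Its \emph{braid monodromy} is $a_*:\pi_1(B)\to P_m$.
\end{dfn}

The function $x:U\to T$ is smooth and surjective with connected fibers. Hence $x_*:\pi_1(U)\to\bff$ is admissible.

\begin{prop}\label{units}
Let $\varphi:\pi_1(V)\to\pi_1(U)$ be admissible. After replacing $V$ by $V^c$ if necessary, there is a morphism
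\[
g=(a',x')=(a'_1,\dots,a'_m,x'):V\to M_{m+1}
\]
such that $\varphi^*$ sends the classes of $x$, $1-x$, $a_j$, $1-a_j$, $x-a_j$ to those of $x'$, $1-x'$, $a_j'$, $1-a_j'$, $x'-a_j'$.
\end{prop}

For the rest of this section we replace $U$ by a finite cover so that $\varphi$ is onto. The homomorphism $x_*$ remains admissible.

\begin{lema}\label{lemx}
The homomorphism $x_*\varphi$ is induced by a morphism or antimorphism $x':V\to T$.
\end{lema}

\begin{proof}
Put $\bff_0:=x_*\pi_1(U)$. By Fact \ref{normal}, this is the orbifold group of the pencil of $x$. It is free, so the counterpart $V\to D$ has no multiple fibers, and $D$ is an affine curve with $\pi_1(D)=\bff_0$. We have to determine the complex structure of $D$.

Let $H$ range over the normal subgroups of finite index of $\bff$ contained in $\bff_0$. Let $E_H\to T$ and $D_H\to D$ be the covers with fundamental group $H$. We identify $H^1(E_H)$ with $H^1(D_H)$.

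\smallbreak
\emph{Step 1. The space $H^1(\bar E_H)$ is a Hodge substructure of $H^1(\bar D_H)$, and $\bff$ acts on it by Hodge automorphisms.}

Choose a finite cover $U_H$ of $U$ on which $(a_1,x)$ lifts to a map $(\tilde a,\tilde x):U_H\to E_H\times E_H$. Let $V_H$ be the corresponding cover of $V$, and let $V_H\to S$ be the counterpart of the pencil of $\tilde a$. The pencils of $\tilde a$ and $\tilde x$ are distinct, so $V_H\to S\times D_H$ is dominant.

Let $\delta\in H^1(\bar E_H)^{\otimes2}$ be the middle K\"unneth component of the diagonal. It is a non-degenerate tensor. The classes in $H^2(E_H\times E_H)$ of the graphs of the deck transformations are the $(1\otimes\gamma)\delta$, $\gamma\in\bff$. Since $a_1\ne x$ everywhere, $U_H$ misses these graphs, and their classes vanish on $U_H$. They are sums of cup products of classes of degree one, and $H^2(\pi_1(U_H))$ injects in $H^2(U_H)$. So they also vanish on $V_H$.

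By Lemma \ref{cup}, each $(\varphi^*\tilde a^*\otimes\gamma)\delta$ defines a morphism of Hodge structures
\[
\ell_\gamma:H^1(\bar S)^\vee(-1)\to H^1(\bar D_H).
\]
As $\varphi^*\tilde a^*$ is injective, the image of $\ell_1$ is $H^1(\bar E_H)$. Since $\ell_\gamma=\gamma\circ\ell_1$, the claim follows.

\smallbreak
\emph{Step 2. The identity of $H$ is induced by a homeomorphism $D_H\to E_H$.}

Let $\gamma\in\bff_0$ be a loop around a puncture of $D$. By Step 1, for every $H$, the powers of $\gamma$ lying in $H$ vanish in $H_1(\bar E_H)$. Suppose that $\gamma$ is not peripheral in $T$. By Fact \ref{surf}(iii), a power of $\gamma$ lifts to a multiple of a non-peripheral simple curve in a finite cover of $T$. We may assume that this curve is non-separating. Indeed, if it separates, we pass to a double cover which is trivial on the curve and non-trivial on both sides. Then, for small $H$, a power of $\gamma$ is non-zero in $H_1(\bar E_H)$, a contradiction. So $\gamma$ is peripheral, and Fact \ref{surf}(i) gives the claim.

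In particular $H^1(\bar E_H,\bz)=H^1(\bar D_H,\bz)$, and the intersection forms agree up to sign. Thus $\bff$ acts on the polarized Jacobian of $\bar D_H$.

\smallbreak
\emph{Step 3. Fix one subgroup $H_0$ as above. For $\gamma\in\bff$, conjugation by $\gamma$ on $H_0$ is induced by an automorphism of $D_{H_0}$.}

Take $H\subset H_0$ so small that $\bar D_H$ has genus at least two and ramifies over every puncture of $D_{H_0}$. By Torelli's theorem, some automorphism $A$ of $\bar D_H$ acts on homology as $\pm\gamma$. The group $\aut\bar D_H$ acts faithfully on homology. Therefore $A$ normalizes the deck group $H_0/H$ and acts on it as $\gamma$ does. So $A$ descends to an automorphism $A_0$ of $\bar D_{H_0}$. It preserves the branch locus, which is the set of punctures.

Since $\aut D_{H_0}$ is finite, the same $A_0$ occurs for a cofinal family of subgroups $H$. Then $A_{0*}(h)$ and $\gamma h\gamma^{-1}$ are conjugate in every finite quotient of $H_0$, for all $h\in H_0$. Free groups are conjugacy separable, and their automorphisms which fix all conjugacy classes are inner \cite{gr}. This proves the claim.

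\smallbreak
Finally, let $r:\bff_0\to PSL(2,\br)$ uniformize $D$. The centralizer of $r(H_0)$ is trivial. By Step 3, for each $\gamma\in\bff$ there is thus a unique $r(\gamma)$ with $r(\gamma h\gamma^{-1})=r(\gamma)r(h)r(\gamma)^{-1}$ for all $h\in H_0$. This extends $r$ to a discrete faithful representation of $\bff$. By Step 2, the three peripheral generators go to parabolic elements. Such a representation is conjugate in $PGL(2,\br)$ to the uniformization of $T$. Hence the inclusion $\bff_0\subset\bff$ is induced by a holomorphic or antiholomorphic finite covering $D\to T$.
\end{proof}

Replacing $V$ by $V^c$ if necessary, we assume that $x'$ is a morphism.

\begin{lema}\label{lema}
For each $j$ there is a morphism $a'_j:V\to T$ such that $x'-a_j'$ is a unit, and $\varphi^*$ sends the classes of $a_j$, $1-a_j$, $x-a_j$ to those of $a_j'$, $1-a_j'$, $x'-a_j'$.
\end{lema}

\begin{proof}
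The functions $a_j$, $t_1:=x/a_j$ and $t_2:=(1-x)/(1-a_j)$ map $U$ to $T$ and are pairwise algebraically independent. Let $S,C_1,C_2$ be the counterparts of their pencils. Write $y:=x'$. We have
\[
[y]=\varphi^*[a_j]+\varphi^*[t_1]\in H(S)\oplus H(C_1).
\]
This is a direct sum of mixed Hodge structures, so both terms lie in $F^1$. Hence $\varphi^*[a_j]=[u]$ for a unit $u$ on $S$, and $y/u$ is a non-constant function on $C_1$. Likewise $\varphi^*[1-a_j]=[v]$ for a unit $v$ on $S$, and $(1-y)/v$ is a non-constant function on $C_2$.

Put $\xi:=\varphi^*[x-a_j]$. Then
\[
\xi-[y]=\varphi^*[1-t_1^{-1}]\in H(C_1),\qquad
\xi-[1-y]=\varphi^*[t_2^{-1}-1]\in H(C_2).
\]
The difference of these classes lies in $F^1$, hence so does each of them. Thus $\xi=[w]$ for a unit $w$, and there are rational functions $G_i$ on $C_i$ with
\[
\dlog\frac wy=G_1\dlog\frac yu,\qquad
\dlog\frac w{1-y}=G_2\dlog\frac{1-y}v .
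\]
Write $\dlog u=\lambda\dlog v$, where $\lambda$ is a rational function on $S$. Subtract the two equations and compare the coefficients of the independent forms $\dlog v$ and $dy$. We obtain $G_2=\lambda G_1$ and $(1-y)G_1+yG_2=-1$. Therefore
\[
-\frac1{G_1}=1+(\lambda-1)u\cdot\frac yu .
\]
So $(\lambda-1)u$ is a function on both $S$ and $C_1$, that is, a constant. It is not zero, because $[u]\ne[v]$. After rescaling $u$ it equals $-1$. Then $\dlog v=du/(u-1)$ and $G_1=(y/u-1)^{-1}$. Integrating, we find that $v$ and $w$ are constant multiples of $1-u$ and $y-u$. We take $a'_j:=u$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{units}]
It remains to show that $a_j'-a_l'$ is a unit for $j\ne l$. The ratios $a_j/a_l$ and $(1-a_j)/(1-a_l)$ are not both constant. By symmetry we assume that the first is not. The maps
\[
s_1:=\frac{a_j}{a_l},\qquad s_2:=\frac{x-a_j}{x-a_l}
\]
from $U$ to $T$ are algebraically independent. The same formulas with primes define units $s_i'$ with $[s'_i]=\varphi^*[s_i]$. They are non-constant functions on the counterparts of the pencils of $s_1,s_2$.

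Restrict these two pencils to the dense open set
\[
V^\circ:=\{a_j'\ne a_l'\}=\{s_1'\ne1\}=\{s_2'\ne1\}.
\]
In $H^1(V^\circ)$ we have, for $i=1,2$,
\[
\varphi^*[a_j-a_l]-[a_j'-a_l']=\varphi^*[1-s_i]-[1-s_i'].
\]
This class comes from two distinct pencils, so it is zero. Hence $[a_j'-a_l']$ extends to $V$, and $a_j'-a_l'$ is a unit on $V$.
\end{proof}

\section{Recovering the braid monodromy}

We return to a fibered variety $U\to B$ and an admissible homomorphism $\varphi:\pi_1(V)\to\pi_1(U)$. Let $\Sigma$ be a fiber, a sphere with $m+3$ punctures, and let $\Pi:=\pi_1(\Sigma)$. Since $U$ is the pull-back of the bundle $M_{m+1}\to M_m$, we have
\begin{equation}\label{fibprod}
\pi_1(U)=\pi_1(B)\times_{P_m}P_{m+1},\qquad \Pi=\ker(P_{m+1}\to P_m).
\end{equation}
Conjugation identifies $P_{m+1}$ with the group of automorphisms of $\Pi$ which fix the conjugacy class of a meridian of each puncture \cite[Chapters 4 and 8]{fm}. We denote the two components of $\varphi$ by $\varphi_B$ and $\rho$, and put $N:=\ker\varphi_B$. The group $N$ is finitely generated.

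Proposition \ref{units} compares $g_*$ and $\rho$ only in homology. We now compare the homomorphisms themselves.

\begin{prop}\label{mono}
Let $g=(a',x')$ be as in Proposition \ref{units}. Suppose that the image of $\varphi$ is normal and that $a'_*(N)=1$. Then $g_*$ and $\rho$ are conjugate in $P_{m+1}$.
\end{prop}

\begin{proof}
The group $\Pi':=\rho(N)$ is normal of finite index $d$ in $\Pi$. Let $q_0:\Sigma'\to\Sigma$ be the corresponding cover and $\Delta$ its deck group.

By hypothesis $g_*(N)\subset\Pi$, so $g_*(N)$ is a finitely generated free group. The class $[x]$ is non-zero on it and vanishes on its finitely generated normal subgroup $g_*(\ker\varphi)$. By Fact \ref{normal} this subgroup is trivial. So there is $\psi:\Pi'\to\Pi$ with $g_*=\psi\rho$ on $N$, and
\begin{equation}\label{equiv}
\psi\bigl(\rho(\gamma)\,z\,\rho(\gamma)^{-1}\bigr)=g_*(\gamma)\,\psi(z)\,g_*(\gamma)^{-1},
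\qquad \gamma\in\pi_1(V),\ z\in\Pi'.
\end{equation}
The classes of $x$, $1-x$ and the $x-a_j$ form a basis of $H^1(\Sigma,\bz)$. Hence $z$ and $\psi(z)$ are homologous in $\Sigma$.

\smallbreak
\emph{Step 1. $\psi$ is induced by an orientation-preserving covering $q:\Sigma'\to\Sigma$ of degree $d$.}

Let $z$ be a meridian of a puncture of $\Sigma'$. Its conjugacy class in $\Pi'$ has a finite orbit under $\pi_1(V)$. By \eqref{equiv}, the class of $\psi(z)$ has a finite orbit under $a'_*\pi_1(V)$. This group contains a pseudo-Anosov class by Fact \ref{is}(ii), so $\psi(z)$ is trivial or peripheral. It is homologous to $z$, and distinct punctures of $\Sigma$ have non-proportional homology classes. Therefore $\psi(z)$ is conjugate to $z$ in $\Pi$.

Replace the punctures by boundary circles. Then $\psi$ is induced by a map which agrees with $q_0$ on the boundary, and so has degree $d$. Fact \ref{surf}(ii), applied to the doubles, shows that $\psi$ is injective. Now apply Fact \ref{surf}(i).

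\smallbreak
\emph{Step 2. $\psi$ extends to an automorphism $h$ of $\Pi$.}

Let $\mu:\pi_1(V)\to\mcg(\Sigma')$ be given by the action on $\Pi'$ through $\rho$. Lift $a'$ to universal covers and compose with the holomorphic embedding $q^*:\teich(\Sigma)\to\teich(\Sigma')$. The resulting map is non-constant, and it is $\mu$-equivariant by \eqref{equiv}. Since the image of $\varphi$ is normal, its commutators with $\Pi$ lie in $\Pi'$. Thus $\Delta\subset\mcg(\Sigma')$ commutes with the image of $\mu$.

Fix $v\in V$. Give $\Sigma$ the complex structure of $T\setminus\{a'_1(v),\dots,a'_m(v)\}$ and pull it back to $\Sigma'$ by $q$. By Fact \ref{is}(i), every class in $\Delta$ is represented by a conformal automorphism $\tau$ of $\Sigma'$. The morphisms $q$ and $q\tau$ from $\Sigma'$ to $T$ both act on $H^1(T)$ as $q_0$ does. By Lemma \ref{tripod}, $q\tau=q$. As $\Delta$ has order $d$, the cover $q$ is Galois with deck group $\Delta$.

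Now $\Pi$ acts faithfully on $\Pi'$ in two ways: by conjugation, and by conjugation on $\psi(\Pi')$. Both actions have as image the preimage in $\aut\Pi'$ of $\Delta\subset\out\Pi'$. Comparing them gives $h$.

\smallbreak
Roots are unique in $\Pi$. So by Step 1, $h$ fixes the conjugacy class of each meridian, and it is conjugation by some $c\in P_{m+1}$. By \eqref{equiv}, the elements $c\rho(\gamma)$ and $g_*(\gamma)c$ act in the same way on $\Pi'$, hence on $\Pi$. They are therefore equal.
\end{proof}

By Fact \ref{is}(i) and the freeness of the action of $P_m$,
\begin{equation}\label{cent}
\text{$b_*\pi_1(V)$ has trivial centralizer in $P_m$}
\end{equation}
for every non-constant morphism $b:V\to M_m$.

\begin{cor}\label{step}
Suppose that the image of $\varphi$ is normal and that $\varphi_B$ is induced by a morphism $f:V\to B$. Then $\varphi$ is induced by a morphism $V\to U$.
\end{cor}

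\begin{proof}
By Lemma \ref{tripod}, $a'_j=a_jf$. In particular, $V$ is not replaced by $V^c$ in Proposition \ref{units}, and $a'_*(N)=1$. So $(f,x')$ is a morphism $V\to U$. Normalize the homomorphism it induces so that $f_*=\varphi_B$. By Proposition \ref{mono}, its second component is $c\rho c^{-1}$ for some $c\in P_{m+1}$. The image of $c$ in $P_m$ centralizes $a'_*\pi_1(V)$, so $c\in\Pi$ by \eqref{cent}. We conclude by \eqref{fibprod}.
\end{proof}

\section{Belyi maps and the position of the singular fibers}

In this section $C$ is a curve and $m\ge2$. We are given a morphism $(a_1,\dots,a_{m-1}):C\to M_{m-1}$ with non-constant components, and a \emph{finite \'etale} morphism $a_m:C\to T$ different from each of them. Let
\[
B:=\{z\in C\mid a_j(z)\ne a_m(z)\text{ for all }j<m\},
\]
and let $U$ be the fibered variety of $a=(a_1,\dots,a_m):B\to M_m$.

The covering $a_m$ fixes the complex structure of $C$, but it says nothing about the points of $C\setminus B$. To control them, consider
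\[
\Lambda:=\ker\bigl(\pi_1(B)\to\pi_1(C)\bigr),\qquad
\Omega:=\ker\bigl(P_m\to P_{m-1}\times\bff\bigr),
\]
where the second map records separately the first $m-1$ points and the last one. Recall that a subgroup $L\subset\Omega$ is \emph{malnormal} if $cLc^{-1}\cap L=1$ for all $c\in\Omega\setminus L$.

\begin{lema}\label{schwarz}
The braid monodromy $a_*:\pi_1(B)\to P_m$ is injective, and $a_*(\Lambda)$ is a malnormal subgroup of $\Omega$.
\end{lema}

\begin{proof}
Since $\pi_1(C)$ injects in $\bff$, the kernel of $a_*$ lies in $\Lambda$. We may thus assume $B\ne C$.

Using $a_m$, identify the universal covers of $C$ and $T$ with the same disk $\bd$. Let $\mathcal A$ be the set of all lifts $\alpha:\bd\to\bd$ of $a_1,\dots,a_{m-1}$. Their graphs are pairwise disjoint, and none of them is the identity. The preimage of $C\setminus B$ is the set $Z\ne\emptyset$ of their fixed points. The space
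\[
W:=\{(z,y)\in\bd\times\bd\mid y\ne\alpha(z)\text{ for all }\alpha\in\mathcal A\}
\]
is a bundle over $\bd$, and its natural map to $M_m$ identifies $\pi_1(W)$ with $\Omega$. The map $\Lambda\to\Omega$ is induced by the diagonal $\bd\setminus Z\to W$.

Let $Q:=\{\alpha(0)\mid\alpha\in\mathcal A\}$, a closed discrete subset of $\bd$. Moving $\alpha(0)$ to $\alpha(z)$ and fixing $\bp^1\setminus\bd$ defines a holomorphic motion parametrized by $z\in\bd$. By S\l odkowski's theorem \cite{sl} it extends to all of $\bp^1$. We obtain a continuous family of homeomorphisms $h_z$ of $\bd$ such that $h_z(\alpha(0))=\alpha(z)$ and each map $z\mapsto h_z(w)$ is holomorphic. This family identifies $W$ with $\bd\times(\bd\setminus Q)$. The second coordinate of the diagonal becomes
\[
\iota:\bd\to\bd,\qquad \iota(z):=h_z^{-1}(z),
\]
and $\iota^{-1}(Q)=Z$.

We claim that $\iota$ is injective. If $\iota$ takes a value $w$ twice, the holomorphic self-map $z\mapsto h_z(w)$ of $\bd$ has two fixed points. By the Schwarz lemma it is the identity. Then $\iota$ is constant, and $w\in Q$ because $Z\neq\emptyset$. So the identity belongs to $\mathcal A$, a contradiction.

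Exhaust $\bd$ by an increasing sequence of closed disks $K_i$ whose boundaries miss $Z$. Each $\iota(K_i)$ is a closed Jordan disk whose boundary misses $Q$. By Van Kampen's theorem, $\pi_1(K_i\setminus Z)$ maps isomorphically onto a free factor of $\Omega=\pi_1(\bd\setminus Q)$. Free factors are malnormal, and so is an increasing union of malnormal subgroups.
\end{proof}

\begin{prop}\label{base}
Every admissible $\varphi:\pi_1(V)\to\pi_1(U)$ with normal image is induced by a morphism or an antimorphism.
\end{prop}

\begin{proof}
Replacing $V$ by $V^c$ if necessary, take $(a',x')$ as in Proposition \ref{units}. By Lemma \ref{transfer}, applied to the cover of $U$ defined by the image of $\varphi$, there is a pencil $V\to D$ with $\pi_1(D)=\pi_1(V)/N$. The classes $[a'_j]$ lie in $H(D)$, so $a'$ factors through $D$ and $a'_*(N)=1$. By Proposition \ref{mono}, $a'$ induces $a_*\varphi_B$.

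In particular $a'_m$ lifts through the covering $a_m$ to a morphism $f:V\to C$, which induces the composite of $\varphi_B$ with $\pi_1(B)\to\pi_1(C)$. By Lemma \ref{tripod}, $a_jf=a'_j$ for all $j$. Since $a'$ takes values in $M_m$, we get $f(V)\subset B$.

Normalize $f_*:\pi_1(V)\to\pi_1(B)$ so that it agrees with $\varphi_B$ modulo $\Lambda$. We know that
\[
a_*f_*=c\,(a_*\varphi_B)\,c^{-1}\qquad\text{for some }c\in P_m .
\]
The maps from $\pi_1(B)$ to $P_{m-1}$ and to $\bff$ kill $\Lambda$. So \eqref{cent} shows that $c\in\Omega$.

If $\Lambda=1$, then $f_*=\varphi_B$. Otherwise choose $\gamma$ with $1\ne\varphi_B(\gamma)\in\Lambda$. Then $f_*(\gamma)\in\Lambda$ too, and malnormality gives $c\in a_*(\Lambda)$. As $a_*$ is injective, $f$ induces $\varphi_B$. Now apply Corollary \ref{step}.
\end{proof}

\section{Construction of rigid open sets}

A \emph{Belyi map} is a non-constant $\beta\in\qbar(x)$ unramified over $T$. By Belyi's theorem \cite{be}, any finite subset of $\bp^1(\qbar)$ is sent into $\{0,1,\infty\}$ by a Belyi map with rational coefficients. By \cite{mo}, if algebraic coefficients are allowed, one may also require that a given algebraic point outside this subset is sent into $T$.

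\begin{cnt}\label{cnt}
Let $X_0\subset X$ be an affine open set over $\qbar$ containing a given point $p$. A general linear projection $\pi:X_0\to\ba^n$ is finite, and it is \'etale over $o_n:=\pi(p)$ by Bertini's theorem. Choose a non-empty hypersurface $Z_n\subset\ba^n$ which contains the branch locus and misses $o_n$.

Suppose that $o_k\notin Z_k\subset\ba^k$ are given, with $k\ge2$. Choose general affine coordinates on $\ba^k$, and let $o_{k-1}$ be the image of $o_k$ when $x_k$ is forgotten. Then:
\begin{itemize}
\item $Z_k$ has a reduced equation $R_k$ which is monic in $x_k$;
\item $x_k$ is not constant on any component of $Z_k$;
\item $x_k(o_k)\in T$, and $x_k(x_k-1)R_k$ has simple roots over $o_{k-1}$.
\end{itemize}
Let $Z_{k-1}\subset\ba^{k-1}$ be the zero set of the discriminant of $x_k(x_k-1)R_k$. It is a non-empty hypersurface missing $o_{k-1}$. Later changes of coordinates on $\ba^{k-1}$ leave $x_k$ unchanged.

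We end with a finite set $Z_1$. Choose a Belyi map $\beta$ with
\[
\beta(Z_1\cup\{\infty\})\subset\{0,1,\infty\},\qquad\beta(o_1)\in T.
\]
Replacing $\beta$ by $1-\beta$ or $4\beta(1-\beta)$ if necessary, we may assume that $\beta(o_1)$ is not a root of unity. Replacing $\beta$ by a high power, we arrange that $\beta(o_1)\ne x_2(o_2)$ and $R_2(o_1,\beta(o_1))\ne0$. Define
\begin{align*}
U_1&:=\{x_1\mid\beta(x_1)\in T,\ R_2(x_1,\beta(x_1))\ne0\},\\
U_2&:=\{(x_1,x_2)\in U_1\times T\mid R_2\ne0,\ x_2\ne\beta(x_1)\},\\
U_k&:=\{(b,x_k)\in U_{k-1}\times T\mid R_k\ne0\},\qquad 3\le k\le n,
\end{align*}
and $U:=\pi^{-1}(U_n)$. Then $p\in U\subset X_0$, and $U\to U_n$ is finite \'etale.
\end{cnt}

Each $U_k\to U_{k-1}$ is a bundle of punctured spheres. So $U_k$ is affine and aspherical, and $\pi_1(U_k)$ is an iterated extension of finitely generated non-abelian free groups. In particular its subgroups of finite index have trivial centralizers. Also, $U_n$ is the complement of a hypersurface containing a level set of each coordinate, so it is a closed subvariety of a torus.

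The next lemma rests on the fact that the Mellin transform detects constructible complexes \cite{gl}. We include the short argument.

\begin{lema}\label{mellin}
Let $f:V\to U$ be a morphism of varieties of the same dimension which is a homotopy equivalence. If $U$ has a finite morphism to a torus $(\bc^*)^r$, then $f$ is an isomorphism.
\end{lema}

\begin{proof}
We first show that a constructible complex $\mathcal K$ on $(\bc^*)^r$ is zero if $H^*_c(\mathcal K\otimes L)=0$ for all rank one local systems $L$. By induction and base change along a coordinate projection, we may take $r=1$. Let $\mathcal H$ be a cohomology sheaf of $\mathcal K$. For general $L$ we have $H^2_c(\mathcal H\otimes L)=0$ for all such $\mathcal H$. So the hypercohomology spectral sequence degenerates, and $H^0_c$ and $H^1_c$ vanish too. Thus $\mathcal H$ has no sections with finite support and has Euler characteristic zero, which forces it to be a local system. Now $H^0_c$ vanishes and the spectral sequence degenerates for every $L$. If $\mathcal H\ne0$, then $H_c^2(\mathcal H\otimes L)\ne0$ for some $L$, a contradiction.

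Let $\mathcal K$ be the cone of the trace map $Rf_!\bc_V\to\bc_U$. By Poincar\'e duality, the trace induces an isomorphism on $H_c^*$ after twisting by any local system. So the direct image of $\mathcal K$ on the torus is zero, and $\mathcal K=0$ because the map to the torus is finite. Every fiber of $f$ therefore has the compactly supported cohomology of a point, and so is a point. A bijective morphism of smooth complex varieties is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We prove (a) for $U_k$ by induction on $k\ge2$. Each coordinate of $U_k$ omits at least two finite values. So uniqueness follows from Lemma \ref{tripod}.

Let $\varphi:\pi_1(V)\to\pi_1(U_k)$ be admissible. Choose a finite \'etale cover $B\to U_{k-1}$ over which $R_k$ splits into linear factors. The pull-back $U_B$ of $U_k$ is a fibered variety. For $k=2$ we take for $B$ the restriction of a finite \'etale cover $C$ of $\beta^{-1}(T)$. This is the situation of \S4, with $a_m=\beta$.

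Choose a finite Galois cover $V_1\to V$ such that $\varphi(\pi_1(V_1))$ is a normal subgroup of $\pi_1(U_B)$. The restriction of $\varphi$ is induced by a morphism or antimorphism $f_1:V_1\to U_k$. For $k=2$ this is Proposition \ref{base}. For $k\ge3$, the induction hypothesis gives a map $V_1\to U_{k-1}$. It lifts to $B$, and Corollary \ref{step} applies to $V_1$ or $V_1^c$.

By uniqueness $f_1$ is invariant under the deck group of $V_1$, so it descends to $f:V\to U_k$. Up to conjugation, $f_*$ and $\varphi$ agree on the normal subgroup $\pi_1(V_1)$, whose image has trivial centralizer. Hence they agree on $\pi_1(V)$. This completes the induction.

Now let $U'$ be any connected finite \'etale cover of $U_n$, for instance $U$ or a cover of $U$. An admissible $\varphi:\pi_1(V)\to\pi_1(U')$ gives a unique map $V\to U_n$, and one of its lifts to $U'$ induces $\varphi$. Only one lift does so, because the image of $\varphi$ has trivial centralizer in $\pi_1(U_n)$. This proves (a) for $U'$. As $U'$ is aspherical, a homotopy equivalence $V\to U'$ is then homotopic to a unique morphism or antimorphism. Lemma \ref{mellin} gives (b).
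\end{proof}

\section{Conjugate varieties}

\begin{proof}[Proof of Theorem \ref{conj}]
We perform Construction \ref{cnt} over $K$, without a marked point, with $\beta\in\bq(x)$ and $R_2(x,\beta(x))\not\equiv0$. Theorem \ref{main}(b) holds for every $U_\sigma$, and $U_\tau^c=U_{\bar\tau}$. So it is enough to arrange that the complex varieties $U_\sigma$ are pairwise non-isomorphic. To do so we enlarge $Z_2$ before choosing $\beta$.

Let $\pi_2$ be $\pi:X_0\to\ba^2$ if $n=2$, and the identity of $\ba^2$ if $n\ge3$. Add to $Z_2$ a general curve $Y_0$ of large degree $e$. By Bertini's theorem, $Y:=\pi_2^{-1}(Y_0)$ is geometrically irreducible. Its smooth completion has non-constant moduli as $Y_0$ varies. Indeed, it degenerates to a singular stable curve when $Y_0$ tends to a union of $e$ general lines. Since $K^s$ is Zariski dense in $\prod_\sigma\bc^s$ for every $s$, we can choose $Y_0$ over $K$ so that the curves $Y_\sigma$ are pairwise non-birational. Then take $\beta$ of very large degree.

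We claim that $U_\sigma$ determines the birational class of $Y_\sigma$. We drop $\sigma$ from the notation. As the coordinates are general, $x_1:U\to U_1$ has connected fibers, and so does $(x_1,x_2):U\to U_2$ if $n\ge3$.

The base of any pencil of $U$ other than $x_1$ is dominated by a fiber of $x_1$. So its first Betti number is bounded independently of $\beta$, whereas $b_1(U_1)>\deg\beta$. Thus $x_1$ is the unique pencil whose base has maximal $b_1$. If $n\ge3$ and $e$ is large, the same argument singles out the pencil $x_2$ on the fibers of $x_1$, because the fibers of $(x_1,x_2)$ depend on neither $Y_0$ nor $\beta$.

In all cases, therefore, $U$ determines the family of curves $\pi_2^{-1}(U_2)\to U_1$. The punctures of its generic fiber correspond to finitely many curves lying over the $x_1$-line. For $e$ large, $Y$ is the unique one of largest degree. This proves the claim.

The last assertion follows because the complement of a proper non-empty affine open subset of $\bp^2$ is a curve.
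\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
Necessity follows from Theorem \ref{main}(b). Conversely, spread out $U$ and a normal crossing compactification over a smooth irreducible $\qbar$-variety. After shrinking the base, Ehresmann's theorem shows that the family is topologically locally trivial. So $U$ is homeomorphic to the fiber over a $\qbar$-point. By hypothesis this fiber is isomorphic to $U$ or $U^c$. In both cases $U$ is defined over $\qbar$.
\end{proof}

\end{document}
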